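# Residual finite-dimensionality and lifting for virtually special groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a virtually compact special group. We prove that $C^*(G)$ is residually finite-dimensional if and only if it has the lifting property, if and only if $G$ has property FD of Lubotzky and Shalom, if and only if $G$ does not contain $F_2\times F_2$. In particular, all cubulated hyperbolic groups have these properties. The main tool is an operator-norm dilation theorem for asymptotic representations, with coefficients in any unital C\*-algebra.

## 1. Introduction

A C\*-algebra is *residually finite-dimensional* (RFD) if its finite-dimensional representations separate points. A group $G$ has *property FD* [LS] if its unitary representations with finite image separate the points of the full algebra $C^*(G)$. Equivalently, every positive definite function on $G$ is a pointwise limit of positive definite functions that factor through finite quotients.

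A unital C\*-algebra has the *lifting property* (LP) if every unital completely positive (ucp) map from it to a quotient C\*-algebra has a ucp lift. The *local lifting property* (LLP) asks for lifts only on finite-dimensional operator subsystems.

**Previous results.** Choi [Ch] proved that $C^*(F_2)$ is RFD, and Exel and Loring [EL] proved that free products preserve RFD. Korchagin [Ko] treated amalgamated products of commutative algebras. His theorem was extended to other central amalgams in [CS, S1]. For general amalgams, Shulman [S2] characterized the weaker MF property.

Lubotzky and Shalom [LS] proved FD for free groups and surface groups. Kirchberg [K2] proved the LP for free groups. The strongest recent result is due to Fournier-Facio and Willett [FW]. They prove FD and the LP for finitely generated 3-manifold groups, limit groups, virtually free-by-cyclic groups, and right-angled Artin groups on chordal graphs.

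In the other direction, $C^*(F_2\times F_2)$ is not RFD, by [K1] and the negative solution of the Connes embedding problem [JNVWY]. Ioana [Io] and Roydor [Ro] showed that it also fails the LLP. Fournier-Facio and Willett ask whether this is the only obstruction among right-angled Artin groups [FW, Question 1.7]. The question was open even for the pentagon.

We show that it is the only obstruction in a much larger class. A group is *virtually compact special* if a finite-index subgroup is the fundamental group of a compact nonpositively curved special cube complex [HW].

**Theorem A.** *For a virtually compact special group $G$, the following are equivalent.*

1. *$G$ has no subgroup isomorphic to $F_2\times F_2$.*
2. *$G$ has property FD.*
3. *$C^*(G)$ is RFD.*
4. *$C^*(G)$ has the LP.*
5. *$C^*(G)$ has the LLP.*

RFD and the LLP pass to subgroups, so the results above give $2\Rightarrow3\Rightarrow1$ and $4\Rightarrow5\Rightarrow1$. The new implications are $1\Rightarrow2$ and $1\Rightarrow4$.

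Call a group *cubulated* if it acts properly and cocompactly on a CAT(0) cube complex. Cubulated hyperbolic groups are virtually compact special by Agol's theorem [Ag]. Theorem A therefore gives FD, RFD and the LP for the following groups.

- All cubulated hyperbolic groups. These include the finitely presented $C'(1/6)$ groups [W1] and the cocompact arithmetic lattices of simplest type in $SO(n,1)$, for every $n$ [BHW].
- Right-angled Artin groups on finite graphs with no induced square. These are exactly the ones without $F_2\times F_2$ [Ka], so the question of [FW] has a positive answer.
- Hyperbolic amalgams $G_1*_HG_2$ of cubulated hyperbolic groups, with $H$ quasiconvex in the amalgam [W2]. For example, $C^*(F)*_{C^*(H)}C^*(F)$ is RFD for every finitely generated malnormal subgroup $H$ of a finitely generated free group $F$.

Theorem A rests on the following result.

**Theorem B.** *Let $G$ be a cubulated hyperbolic group and $B$ a unital C\*-algebra. Let $\tau_n:G\to U(M_{d_n}(B))$ be maps with $\|\tau_n(gh)-\tau_n(g)\tau_n(h)\|\to0$ for all $g,h$. Then there are homomorphisms $\rho_n:G\to U(M_{k_n}(B))$ and isometries $j_n\in M_{k_n\times d_n}(B)$ such that*
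$$\|j_n^*\rho_n(g)j_n-\tau_n(g)\|\to0\qquad(g\in G).$$
*If $B=\mathbb C$, each $\rho_n$ can be chosen with finite image.*

**Idea of the proof.** We damp the asymptotic representation by the positive definite kernel $t^{d(x,y)}$ of the cube complex. After damping, the subspaces attached to convex sets satisfy only the obvious linear relations, and these relations survive small perturbations. We then build exact representations by induction on the number of hyperplane orbits: first on walls, then on the pieces between them, and then on their union. Hyperbolicity ensures that the inner products we have to choose are indexed by pairs with trivial stabilizer. So we never have to correct an approximate intertwiner. For Theorem A, we also remove all flats by cutting a sparse periodic family of hyperplanes.

## 2. Cube complexes

We identify a CAT(0) cube complex $X$ with its vertex set and use the graph metric $d$. Thus $d(x,y)$ counts the hyperplanes separating $x$ from $y$. We use the following standard facts.

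Convex sets are the intersections of half-spaces. They span CAT(0) subcomplexes and have the Helly property. The carrier of a hyperplane is convex, and so are its two sides. A nonempty convex set $S$ has a gate map $\mathfrak g_S:X\to S$, satisfying
$$d(x,s)=d(x,\mathfrak g_Sx)+d(\mathfrak g_Sx,s)\qquad(s\in S).$$
The hyperplanes separating $x$ from $\mathfrak g_Sx$ are those separating $x$ from $S$. If a convex set $S'$ meets $S$, then $\mathfrak g_S(S')=S\cap S'$.

Let $G$ act freely and cocompactly on $X$ with special quotient. Then $G$ is torsion-free. By [HW, §§6–7]:

**(Sep)** Every subgroup of $G$ that acts cocompactly on a convex set is an intersection of finite-index subgroups.

The *colour* of an edge or hyperplane is the $G$-orbit of the hyperplane. Two colours *cross* if they are the colours of the two directions of some square. After passing to a finite-index subgroup, we may assume the following [HW, §3].

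- **(S1)** The edges have a $G$-invariant orientation in which opposite edges of a square are parallel.
- **(S2)** Distinct edges at a vertex have distinct colours.
- **(S3)** Two edges at a vertex whose colours cross span a square.

Let $\mathbb A$ be the right-angled Artin group generated by the colours, in which crossing colours commute. For any vertex $o$, reading the oriented colours along a path from $o$ to $go$ defines an injective homomorphism $\theta:G\to\mathbb A$ [HW, §4].

Suppose that $X$ is hyperbolic. Fix an integer $\delta\ge1$ such that each vertex on a side of a geodesic triangle is within $\delta$ of a vertex on another side. We may then also assume:

- **(S4)** Distinct hyperplanes of the same colour have carriers at distance greater than $5\delta$.

Indeed, for a hyperplane $h$, the elements $g\notin G_h$ that move its carrier within $5\delta$ of itself form finitely many double cosets of $G_h$. By (Sep), a finite-index subgroup containing $G_h$ avoids them. Intersect the normal cores of these subgroups over orbit representatives $h$.

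We assume (S1)–(S3) throughout. In Sections 4–6 we also assume hyperbolicity and (S4).

## 3. Gluing along one colour

Fix a unital C\*-algebra $B$. A *module* is a Hilbert $B$-module isomorphic to $pB^k$ for a projection $p\in M_k(B)$. When $B=\mathbb C$, a *based* module is one with a distinguished basis, not necessarily orthogonal. A *based* map sends basis vectors to basis vectors. A representation by based maps has finite image.

The first lemma uses rational weights, as in [Bo].

**Lemma 1.** *Let $\Lambda=A*_CA'$ be an amalgam of finite groups. Suppose vectors $u_1,\dots,u_s$ in a finite-dimensional unitary representation of $\Lambda$ satisfy finitely many relations of the form $gu_i=u_j$. Then there are vectors in a finite permutation representation of $\Lambda$ that satisfy the same relations exactly, with inner products arbitrarily close to $\langle u_i,u_j\rangle$.*

*Proof.* By adding intermediate vectors, we may assume that each relation has $g\in A\cup A'$. Let $m$ be the dimension. On the unit sphere, with its uniform probability measure, put $f_i(z)=\chi(\sqrt m\langle u_i,z\rangle)$. Here $\chi$ is a finite-valued Borel function uniformly close to the identity on a large disc. Then $\int f_i\overline{f_j}$ is close to $\langle u_i,u_j\rangle$, and $f_j(gz)=f_i(z)$ for each relation.

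Choose a finite $C$-invariant Borel partition $\alpha$ on whose atoms all the $f_i$ are constant. Choose finite refinements $\beta,\beta'$ invariant under $A,A'$ respectively. The sets $A\times\beta$ and $A'\times\beta'$ carry free diagonal actions and invariant probability measures. These measures have the same image under the natural $C$-maps to $\alpha$.

These conditions on the weights define a rational polytope, so we may perturb the weights to be rational. Clear denominators and replace each point by the corresponding number of copies. We obtain a free $A$-set and a free $A'$-set whose fibres over each atom of $\alpha$ have equal size. They are therefore isomorphic as $C$-sets over $\alpha$. Identifying them gives a finite $\Lambda$-set $\Omega$ with a map to $\alpha$. The pullbacks of the $f_i$ to $L^2(\Omega)$, with the uniform probability measure, are the required vectors. ∎

Let $K\le G$ act cocompactly on a convex set $Y$, and fix a colour $c$. Let $\mathcal E$ be the set of hyperplanes of colour $c$ crossing $Y$. For $e\in\mathcal E$, let $Y_e$ be the intersection of $Y$ with the carrier of $e$. Call the components of $Y$ minus its $c$-edges *pieces*.

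Each $e$ is adjacent to two pieces. The stabilizer $K_v$ of a piece $v$ acts cocompactly on $v$, and $K_e$ acts cocompactly on each side of $Y_e$. These pieces and sides are convex and contain no $c$-edges. In particular, $K_v$ and $K_e$ are finitely generated.

The next lemma is a Hilbert-module version of the canonical completion of [HW]. An *action* of $K$ on a family of modules $(W_v)$ consists of unitaries $k:W_v\to W_{kv}$ that compose according to the group law.

**Lemma 2 (Gluing).** *Suppose $K$ acts on families of modules $(W_v)$ and $(L_e)$. Let $i_{ve}:L_e\to W_v$, for $e$ adjacent to $v$, be an equivariant family of isometries. Then there are a unitary representation $\rho$ of $K$ on a module $W$ and isometries $J_v:W_v\to W$ such that*
$$\rho(k)J_v=J_{kv}k,\qquad J_vi_{ve}=J_{v'}i_{v'e},\tag{1}$$
*where $v,v'$ are the pieces adjacent to $e$. If $B=\mathbb C$ and all the data are based, then $W,\rho,J_v$ can be chosen based.*

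*Proof.* Write $v(y)$ for the piece containing $y$. Let $W$ consist of the equivariant sections $y\mapsto f(y)\in W_{v(y)}$, with the inner product summed over $Y/K$. Let $\varepsilon_y:W_{v(y)}\to W$ send $u$ to the section supported on $Ky$ with value $u$ at $y$. This is an isometry, and $\varepsilon_{ky}k=\varepsilon_y$.

For each colour $a$, define a self-adjoint unitary $\sigma_a$ on $W$. If $Y$ has no $a$-edge at $y$, put $(\sigma_af)(y)=f(y)$. If $yy'$ is such an edge, put
$$(\sigma_af)(y)=\begin{cases}f(y'),&a\ne c,\\ (1-ii^*)f(y)+i\,i'^*f(y'),&a=c.\end{cases}$$
In the second case $i=i_{v(y)e}$ and $i'=i_{v(y')e}$, where $e$ is dual to $yy'$. By (S1) and (S2), the vertices $y,y'$ lie in different orbits.

If $a$ and $b$ cross, then $\sigma_a$ and $\sigma_b$ commute. Indeed, by (S2), (S3) and convexity, each component of the $\{a,b\}$-coloured subgraph of $Y$ is a vertex, an edge or a square. On a vertex or an edge, one of the two operators is the identity. On a square, say with $b\ne c$, the operator $\sigma_a$ acts in the same way on both $a$-edges, and $\sigma_b$ swaps them.

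Fix $y_0\in Y$. Put $w_y=\sigma_{a_1}\cdots\sigma_{a_m}$, where $a_1,\dots,a_m$ are the colours along a path in $Y$ from $y_0$ to $y$. This is independent of the path, since $Y$ is simply connected. Set $\rho(k)=w_{ky_0}$. Then $w_{ky}=\rho(k)w_y$, so $\rho$ is a representation.

Across an edge $yy'$ of colour $a\ne c$ we have $\sigma_a\varepsilon_{y'}=\varepsilon_y$. Across a $c$-edge we have $\sigma_c\varepsilon_{y'}i'=\varepsilon_yi$. Hence $J_{v(y)}=w_y\varepsilon_y$ is well defined and satisfies (1).

Now suppose the data are based. Let $\mathcal F$ be the finite-dimensional real vector space of $K$-invariant families $(\mu_v)$ of Hermitian forms on the $W_v$ whose two pullbacks to each $L_e$ agree. Let $\mathcal F_+$ be the open subset of positive definite families. Let $\mathcal C$ consist of the families $\langle J_v\cdot,J_v\cdot\rangle$, where the $J_v$ are linear maps satisfying (1) into a finite-dimensional unitary representation with finite image. Taking direct sums shows that $\mathcal C$ is a convex cone in $\mathcal F$.

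We claim that $\mathcal F_+\subset\overline{\mathcal C}$. Given $\mu\in\mathcal F_+$, carry out the construction above with the inner products $\mu$. The $\sigma_a$ with $a\ne c$ permute a basis of $W$, so they generate a finite group $A$. Let $C\le A$ be generated by the $\sigma_a$ with $a$ crossing $c$. The words defining $\rho$ give a factorization of $\rho$ through $A*_C(C\times\mathbb Z/2)$.

The group $K$ has finitely many orbits of basis vectors of the $W_v$ and $L_e$, with finitely generated stabilizers. So a solution of (1), in any representation, amounts to finitely many vectors $u_i$ satisfying finitely many relations $ku_i=u_j$. After adding finitely many translates to the list, their inner products determine the associated element of $\mathcal F$. Lemma 1 now proves the claim.

A convex set in finite dimensions contains the interior of its closure, so $\mathcal F_+\subset\mathcal C$. Let $\mu$ be the given family of inner products, and let $\mu_0\in\mathcal F$ make all the bases orthonormal. For small $\eta>0$, realize $\mu-\eta\mu_0\in\mathcal F_+$ by maps $J_v'$ as in the definition of $\mathcal C$. Each $J'_v$ is injective, and the images of all basis vectors form a finite $K$-set $\Omega$. Take $W$ to be the vector space with basis $\Omega$ and inner product $\langle\omega,\omega'\rangle+\eta\,1_{\omega=\omega'}$. The induced based maps $W_v\to W$ are isometries satisfying (1). ∎

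## 4. Patterns

The following structure records which of the representations constructed so far are contained in which others.

**Definition.** For $K\le G$, a *$K$-pattern* is a poset $\mathcal P$ with an order-preserving $K$-action whose minimal elements form the $K$-set $X$. Each $p\in\mathcal P$ has a nonempty convex *core* $Y_p\subset X$, with $Y_{kp}=kY_p$ and $Y_x=\{x\}$ for $x\in X$. We require:

- **(P1)** Chains have bounded length, and each vertex lies in finitely many cores.
- **(P2)** For some $R$, the order is generated by relations $r<p$ with $d(Y_r,Y_p)\le R$.
- **(P3)** If $p,q$ are not both vertices and $d(Y_p,Y_q)\le5\delta$, then $p,q$ are comparable.
- **(P4)** Each set $S_p=\{x\in X:x\le p\}$ is convex.

A pattern is countable. For $p\notin X$, the set $S_p$ contains the $5\delta$-neighbourhood of $Y_p$. The *height* of $p$ is the greatest length of a chain with top $p$.

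Slimness of quadrilaterals gives the following fact.

**(H)** If two vertices of a geodesic lie within $D$ of a convex set, then each vertex between them, at distance greater than $D+2\delta$ from both, lies within $2\delta$ of that set.

**Lemma 3.** *Assume only (P1) and (P2). For each $\ell$ there is an integer $N(\ell)$ with the following property. Let $s,s'\le p$, and let $\gamma$ be a geodesic whose ends lie within $\ell$ of $Y_s$ and $Y_{s'}$ respectively. Then for all but at most $N(\ell)$ vertices $z$ of $\gamma$, there is $r\in\mathcal P\setminus X$ with $d(z,Y_r)\le2\delta$ and with $s\le r\le p$ or $s'\le r\le p$.*

*Proof.* Join $s$ and $s'$ to $p$ by chains of generating relations. The ends of $\gamma$ are then joined by boundedly many geodesic segments, each lying in a core of one of the chains or having length at most $\max(R,\ell)$. So $\gamma$ lies in the $D$-neighbourhood of these boundedly many cores, where $D$ depends only on $\ell$ and the pattern.

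For each core, (H) shows that all but $2(D+2\delta+1)$ of the vertices of $\gamma$ within $D$ of it are within $2\delta$ of it. A core that is a single vertex is within $D$ of at most $2D+1$ vertices of $\gamma$. ∎

**Lemma 4.** *Let $p,q$ belong to a $K$-pattern.*

*(a) There is a finite set of common lower bounds of $p,q$ such that every common lower bound lies below one of them.*

*(b) If $S_p\cap S_q=\emptyset$, then $\mathfrak g_{S_p}(S_q)$ is finite.*

*(c) If $p,q$ are incomparable, the stabilizer of $\{p,q\}$ in $K$ is trivial.*

*Proof.* Fix a vertex $y$. Choose $\ell\ge d(y,Y_p),\,d(y,Y_q),\,d(S_p,S_q)$, and put $N=N(\ell)$.

Suppose $s\le p$ and $s'\le q$. Suppose also that $x$ lies within $\ell$ of both $Y_s$ and $Y_{s'}$, and that $d(y,x)\ge2N$. Apply Lemma 3 to a geodesic from $y$ to $x$, once for the pair $s,p$ and once for $s',q$. One of its first $2N+1$ vertices lies within $2\delta$ of the cores of non-vertices $r,r'$ with $s\le r\le p$ and $s'\le r'\le q$. By (P3), these are comparable. The smaller one is a common lower bound of $p,q$ whose core meets the ball $B(y,2N+2\delta)$.

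For (a), let $s=s'$ be a common lower bound and take $x\in Y_s$. Either $Y_s$ itself meets this ball, or the argument above applies. Only finitely many cores meet the ball.

For (b), there is no common lower bound. So only finitely many $x\in S_p$ lie within $\ell$ of $S_q$. If $x\in\mathfrak g_{S_p}(S_q)$, each hyperplane separating $x$ from $S_q$ separates $S_p$ from $S_q$. Hence $d(x,S_q)\le\ell$.

For (c), consider the vertices within $D$ of both cores. This set is nonempty for large $D$. It is finite: this is clear if $p$ or $q$ is a vertex, and otherwise follows from (H) and (P3). Its stabilizer is therefore finite, hence trivial. ∎

Call a finite set $\Phi\subset\mathcal P$ *closed* if, for all $p,q\in\Phi$, every common lower bound of $p,q$ lies below a common lower bound that belongs to $\Phi$.

Every finite subset of a downward closed set $I$ lies in a closed subset of $I$. To see this, repeatedly add the finite sets from (a) for incomparable pairs not yet treated. The greatest height of a newly added element drops in each round, so the process stops.

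**Lemma 5 (Adding walls).** *Let $K,Y,\mathcal E,Y_e$ be as in Section 3, let $\mathcal P$ be a $K$-pattern, and let $R\ge5\delta$. Then $\mathcal P$ extends to a $K$-pattern $\mathcal P'=\mathcal P\sqcup\mathcal E$ in which each $e\in\mathcal E$ is maximal, has core $Y_e$, and lies above every $p\in\mathcal P$ with $d(Y_p,Y_e)\le R$.*

*Proof.* First add just the stated relations and their consequences. Then (P1)–(P3) hold; for two elements of $\mathcal E$, use (S4). Let $N(\cdot)$ be given by Lemma 3 for this poset, and put $N=N(0)$ and $N'=N(N+1)$.

Let $S$ be the set of vertices below $e$, and let $\widehat S$ be its convex hull. We will show that $\widehat S\setminus S$ lies within a uniform distance of $Y_e$. Adding the relations $x<e$ for $x\in\widehat S$ then gives (P4) and preserves the other axioms.

The set $S$ is connected, being the union of the $R$-neighbourhood of $Y_e$ and convex sets meeting it. By Lemma 3, geodesics with ends in $S$ stay within $N$ of $S$.

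It follows that $\widehat S$ lies within $(N+\delta)\dim X$ of $S$; compare [Ha]. Indeed, take $x\in\widehat S$ and $z_0\in S$. By Dilworth's theorem, the hyperplanes separating them split into $m\le\dim X$ nested chains. Choose $y_i\in S$ on the same side as $x$ of every hyperplane in the $i$-th chain. Let $z_i$ be the median of $z_{i-1},y_i,x$. Then $z_m=x$. Since $z_i$ lies on a geodesic from $z_{i-1}$ to $y_i$, we have $d(z_i,S)\le d(z_{i-1},S)+N+\delta$.

By considering a shortest path from a point of $\widehat S\setminus S$ to $S$, it now suffices to prove the following claim.

*If $x\in\widehat S$ is adjacent to $x_0\in S$ and $d(x_0,Y_e)>2N'+2\delta$, then $x\in S$.*

Let $h$ be the hyperplane dual to $x_0x$. The connected set $S$ meets both sides of $h$, so it contains an edge dual to $h$. Take a geodesic from $x_0$ to the nearer end of that edge. It lies in the carrier of $h$. By Lemma 3, one of its first $N+1$ vertices is either that end or lies within $2\delta$ of the core of a non-vertex $r\le e$. In both cases, its neighbour $x_1$ across $h$ belongs to $S$. Thus $d(x_0,x_1)\le N+1$, and $x$ lies on a geodesic from $x_0$ to $x_1$.

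Apply Lemma 3 to a geodesic from $x_0$ to $Y_e$, for the pairs $x_0,e$ and $x_1,e$. One of its first $2N'+1$ vertices is within $2\delta$ of the cores of non-vertices $r_0,r_1$ with $x_i\le r_i\le e$. Neither is $e$, by the assumption on $x_0$. They are comparable, so the larger one, $r\in\mathcal P$, has $x_0,x_1\in S_r$. Since $S_r$ is convex, $x\in S_r\subset S$. ∎

## 5. Kernels

### Models

Fix $0<t<1$. We use the standard Hilbert space of the kernel $t^{d(x,y)}$; compare [NR]. Choose unit vectors $a_\pm\in\mathbb C^2$ with inner product $t$. In an infinite tensor product indexed by the hyperplanes, let $\xi_x$ have factor $a_+$ or $a_-$ according to the side containing $x$. Then $\langle\xi_x,\xi_y\rangle=t^{d(x,y)}$.

Let $H(S)$ be the closed span of $\{\xi_x:x\in S\}$, and let $P_S$ be the projection of $H(X)$ onto it. For a half-space $A$, the map $\xi_x\mapsto1_A(x)\xi_x$ is bounded, since it acts on one tensor factor.

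For nonempty convex $S$ we have $P_S\xi_x=t^{d(x,S)}\xi_{\mathfrak g_Sx}$. So for nonempty convex $S,S'$, the range of $P_SP_{S'}$ lies in $H(\mathfrak g_S(S'))$. Applying this also to the adjoint gives
$$P_SP_{S'}=P_{\mathfrak g_S(S')}P_{\mathfrak g_{S'}(S)}.\tag{2}$$
If $S$ meets $S'$, this equals $P_{S\cap S'}$.

A *model* for a pattern $\mathcal P$ is a Hilbert space $\mathcal H=(H(X)\otimes\mathcal H_0)\oplus\mathcal N$, together with projections $Q_p$ on $\mathcal N$ such that
$$Q_x=0\quad(x\in X),\qquad Q_pQ_q=\bigvee_{r\le p,q}Q_r.\tag{3}$$
In particular, the $Q_p$ commute and increase with $p$. Put $\Pi_p=(P_{S_p}\otimes1)\oplus Q_p$ and $\mathcal H_p=\Pi_p\mathcal H$. For $\Phi\subset\mathcal P$, put $\Pi_\Phi=\bigvee_{p\in\Phi}\Pi_p$.

**Lemma 6.** *(a) For closed $\Phi$, the sequence*
$$\bigoplus_{r<p\text{ in }\Phi}\mathcal H_r\longrightarrow\bigoplus_{p\in\Phi}\mathcal H_p\longrightarrow\mathcal H$$
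*is exact in the middle, and the second map has closed range. Here the first map places $u$ in slot $p$ and $-u$ in slot $r$, and the second is summation.*

*(b) For incomparable $p,q$, there are closed sets $\Psi\subset\{r<p\}$ and $\Psi'\subset\{s<q\}$ with $\Pi_p\Pi_q=\Pi_\Psi\Pi_{\Psi'}$.*

*Proof.* (a) Choose finitely many hyperplanes so that any two disjoint sets $S_p,S_q$, with $p,q\in\Phi$, are separated by one of them. They divide $X$ into finitely many convex cells $A$. The bounded half-space maps express $\mathcal H$ as the topological direct sum of $\mathcal N$ and the spaces $H(A)\otimes\mathcal H_0$. Each $\mathcal H_p$ splits accordingly, so we may treat the summands separately.

If $S_p$ and $S_q$ both meet $A$, then they meet each other. By the Helly property they meet inside $A$. Hence (2), (3) and closedness show that, in each summand, the projections $E_p$ onto the parts of the $\mathcal H_p$ satisfy
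$$E_pE_q=\bigvee\{E_r:r\in\Phi,\ r\le p,q\}.$$
They therefore commute. On each joint spectral subspace, the set $\{p:E_p=1\}$ is empty or has a least element. The assertion is immediate on such a subspace.

(b) If $S_p$ meets $S_q$, let $\Psi=\Psi'$ be a closed set of common lower bounds containing the set from Lemma 4(a). Otherwise $Q_pQ_q=0$, and we take $\Psi=\mathfrak g_{S_p}(S_q)$ and $\Psi'=\mathfrak g_{S_q}(S_p)$. These are finite sets of vertices by Lemma 4(b), hence closed. In both cases, apply (2) and (3). ∎

### Sequences of modules

An *object* is a sequence $L=(L_n)$ of modules. A *morphism* is a bounded sequence of module maps, two sequences being identified if they agree for all large $n$. So an identity between morphisms holds **exactly** for large $n$, with a threshold that may depend on the identity. A morphism is *null* if its norms tend to zero.

Fix a faithful representation of $\ell^\infty(B\otimes\mathbb K)/c_0(B\otimes\mathbb K)$, where $\mathbb K$ denotes the compact operators. It assigns a Hilbert space $\bar L$ to each object and an operator $\bar T$ to each morphism. We have $\bar T=0$ exactly when $T$ is null. Call the operators $\bar T$ *liftable*.

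The liftable operators on $\bar L$ form a unital C\*-algebra. Thus the pseudo-inverse of a positive liftable operator with closed range is liftable. Also, if $T$ is self-adjoint and $\bar T$ is positive and invertible, then $T$ is positive and invertible.

**Definition.** A *kernel* on a $K$-pattern consists of objects $L_p$, an action by unitary morphisms $k:L_p\to L_{kp}$, and morphisms $\kappa(p,q):L_q\to L_p$ such that
$$\kappa(p,p)=1,\qquad\kappa(p,q)^*=\kappa(q,p),\qquad\kappa(kp,kq)k=k\kappa(p,q),$$
$$\kappa(p,q)\kappa(q,s)=\kappa(p,s)\qquad(s\le q).\tag{4}$$
We also require a model and isometries $\iota_p:\bar L_p\to\mathcal H$, with range $\mathcal H_p$, such that $\bar\kappa(p,q)=\iota_p^*\iota_q$.

For $r\le p$, the morphism $\kappa(p,r)$ is an isometry. It corresponds to the inclusion $\mathcal H_r\subset\mathcal H_p$.

For closed $\Phi$, put $L_\Phi=\bigoplus_{p\in\Phi}L_p$ and $\kappa_\Phi=(\kappa(p,q))_{p,q\in\Phi}$. Define $\partial_\Phi:\bigoplus_{r<p\text{ in }\Phi}L_r\to L_\Phi$ by placing $\kappa(p,r)u$ in slot $p$ and $-u$ in slot $r$. By (4) and Lemma 6(a),
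$$\kappa_\Phi\partial_\Phi=0,\qquad \Delta_\Phi:=\kappa_\Phi+\partial_\Phi\partial_\Phi^*\ \text{ is positive and invertible}.\tag{5}$$
Hence $\kappa_\Phi\ge0$, because $\kappa_\Phi^3=\kappa_\Phi\Delta_\Phi\kappa_\Phi$. Since $\Delta_\Phi$ commutes with $\kappa_\Phi$, every morphism $f$ out of $L_\Phi$ satisfies
$$f\partial_\Phi=0\quad\Longrightarrow\quad f=f\Delta_\Phi^{-1}\kappa_\Phi.\tag{6}$$

**Lemma 7 (Extension).** *Let $\kappa$ be a kernel on $\mathcal P$, and let $\mathcal P'$ be as in Lemma 5. Suppose $K$ acts on objects $(L_e)_{e\in\mathcal E}$. Let $j^e_p:L_p\to L_e$, for $p<e$, be an equivariant family with $(j^e_p)^*j^e_q=\kappa(p,q)$. Then $\kappa$ extends to a kernel on $\mathcal P'$ with $\kappa(e,p)=j^e_p$ for $p<e$.*

*Proof. Step 1: the model.* The rule $\bar j^e_pu\mapsto\iota_pu$ identifies the closed span of the ranges of the $\bar j^e_p$ with the range of
$$(P_{S_e}\otimes1)\oplus\bigvee_{p<e}Q_p.$$
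Let $\mathcal N_e$ be the orthogonal complement of that span in $\bar L_e$. Replace $\mathcal N$ by $\mathcal N\oplus\bigoplus_e\mathcal N_e$, and put $Q_e=\bigvee_{p<e}Q_p+1_{\mathcal N_e}$. Since the $Q_p$ commute, (3) holds on $\mathcal P'$. We obtain isometries $\iota_e$ onto $\mathcal H_e$ with $\iota_e\bar j^e_p=\iota_p$.

The formula $\iota_pu\mapsto\iota_{kp}\bar ku$ defines a unitary action on the closed span of the old spaces $\mathcal H_p$. Also, $\bar k$ maps $\mathcal N_e$ onto $\mathcal N_{ke}$. So the operators $\iota_p^*\iota_q$ are equivariant for all $p,q\in\mathcal P'$.

They are also liftable. This is known when $p,q$ are comparable or both lie in $\mathcal P$. Otherwise, take $\Psi,\Psi'$ from Lemma 6(b). They lie in $\mathcal P$, since the new elements are maximal. Let $\iota_\Psi$ be the row $(\iota_r)_{r\in\Psi}$. It has closed range, so $\Pi_\Psi=\iota_\Psi\bar\kappa_\Psi^{\dagger}\iota_\Psi^*$, where $\dagger$ denotes the pseudo-inverse. Therefore
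$$\iota_p^*\iota_q=(\iota_p^*\iota_\Psi)\,\bar\kappa_\Psi^\dagger\,(\iota_\Psi^*\iota_{\Psi'})\,\bar\kappa_{\Psi'}^\dagger\,(\iota_{\Psi'}^*\iota_q),$$
and each factor is liftable.

*Step 2: exact lifts.* We need equivariant lifts $\kappa(p,q)$ of $\iota_p^*\iota_q$ satisfying
$$\kappa(r,p)\kappa(p,q)=\kappa(r,q)\quad(r<p),\qquad\kappa(p,q)\kappa(q,s)=\kappa(p,s)\quad(s<q).\tag{7}$$
For old pairs and comparable pairs, the lifts are prescribed. They satisfy (7), because $j^e_q\kappa(q,s)=j^e_s$ for $s\le q<e$. To check this identity, note that the difference $D$ of its two sides has $D^*D=0$.

For the remaining pairs, induct on the sum of the heights. By Lemma 4(c), it suffices to treat one pair in each orbit of unordered pairs, and then extend by equivariance and adjoints.

Let $T$ be any lift of $\iota_p^*\iota_q$. Take arbitrary closed sets $\Psi\subset\{r<p\}$ and $\Psi'\subset\{s<q\}$. Consider the rows
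$$a=(\kappa(p,r))_{r\in\Psi},\qquad b=(\kappa(q,s))_{s\in\Psi'}.$$
Then $a^*a=\kappa_\Psi$ and $b^*b=\kappa_{\Psi'}$. Put $a^+=\Delta_\Psi^{-1}a^*$ and $b^+=\Delta_{\Psi'}^{-1}b^*$. The errors in (7) are the null morphisms
$$U=(\kappa(r,q))_{r\in\Psi}-a^*T:L_q\to L_\Psi,\qquad V=(\kappa(p,s))_{s\in\Psi'}-Tb:L_{\Psi'}\to L_p.$$
The induction hypothesis gives $U^*\partial_\Psi=0$, $V\partial_{\Psi'}=0$ and $Ub=a^*V$. Also $b\partial_{\Psi'}=0$. By (6),
$$a^*(a^+)^*U=U,\qquad Vb^+b=V,\qquad bb^+b=b.$$
Set
$$T'=T+(a^+)^*U(1-bb^+)+Vb^+.$$
Then $T'-T$ is null, $a^*T'=a^*T+U$, and $T'b=Tb+V$. So $T'$ satisfies (7) for $r\in\Psi$ and $s\in\Psi'$.

Finally, exhaust $\{r<p\}$ and $\{s<q\}$ by increasing closed sets, obtaining solutions $T^{(m)}$. Fix representative sequences for all the morphisms involved. Choose $n_1<n_2<\cdots$ so that, for $n\ge n_m$, the $m$-th finite system holds at index $n$ and $\|T^{(m)}_n-T_n\|\le1/m$. Put $\kappa(p,q)_n=T^{(m)}_n$ for $n_m\le n<n_{m+1}$. This lift satisfies all of (7). ∎

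## 6. Realizing kernels

A *realization* of a kernel consists of an object $W$, genuine unitary representations $\rho_n$ of $K$ on $W_n$, and morphisms $j_p:L_p\to W$ with
$$j_p^*j_q=\kappa(p,q),\qquad\rho(k)j_p=j_{kp}k.\tag{8}$$
As above, it follows that $j_p\kappa(p,r)=j_r$ for $r\le p$.

For $B=\mathbb C$, a morphism between sequences of based modules is *based* if its terms are based for large $n$. A kernel is *based* if its modules, its action, and the morphisms $\kappa(p,r)$ with $r\le p$ are based. A realization is *based* if all $W_n,\rho_n,j_p$ are based.

**Proposition 8.** *Let $K\le G$ act cocompactly on a nonempty convex set $Y$. Every kernel on a $K$-pattern has a realization. Every based kernel has a based realization.*

*Proof.* By a diagonal argument like the one just used, it suffices to solve the following finite problem. Given a closed set $\Phi\subset\mathcal P$ and a finite set $\Sigma\subset K$, find $W,\rho$ and $(j_p)_{p\in\Phi}$ satisfying those equations in (8) that involve only elements of $\Phi$ and $\Sigma$. We induct on the number of colours occurring in $Y$.

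If there are none, then $Y$ is a vertex and $K$ is trivial. Take $W=L_\Phi$, and let $j_p$ be the restriction of $\kappa_\Phi^{1/2}$ to $L_p$.

In the based case, use instead $L_\Phi/\operatorname{ran}\partial_\Phi$ with the form induced by $\kappa_\Phi$. By (5), this form is positive definite for large $n$. The range of $\partial_\Phi$ is spanned by differences of basis vectors, so the images of the basis vectors form a basis of the quotient.

Now suppose the colour $c$ occurs in $Y$, and use the notation of Section 3. Fix $y_0\in Y$, in a piece $v_0$. Let $\mathcal E_0\subset\mathcal E$ be the finite set of hyperplanes separating $y_0$ from some $ky_0$ with $k\in\Sigma$. Apply Lemma 5 with $R$ so large that $p<e$ for all $p\in\Phi$ and $e\in\mathcal E_0$.

*Walls.* The group $K_e$ acts cocompactly on a side of $Y_e$, which has fewer colours than $Y$. By induction, $\kappa$ has a realization $(L_e,\rho^e,j^e)$ for $K_e$.

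We make these choices equivariantly. Choose a realization for each orbit representative $e_0$, and for each $e$ in its orbit choose $k_e$ with $e=k_ee_0$. Put $L_e=L_{e_0}$ and $j^e_p=j^{e_0}_{k_e^{-1}p}k_e^{-1}$. Let $k:L_e\to L_{ke}$ be $\rho^{e_0}(k_{ke}^{-1}kk_e)$. This is a genuine action at each index $n$. Lemma 7, applied to the $j^e_p$ with $p<e$, extends $\kappa$ to $\mathcal P'$.

*Pieces.* Each piece also has fewer colours than $Y$. By induction, the extended kernel has realizations $(W_v,\rho^v,j^v)$ for the groups $K_v$. Choose them equivariantly in the same way.

*Gluing.* For $e$ adjacent to $v$, put $i_{ve}=j^v_e$. There are finitely many orbits of such pairs, and their stabilizers $K_e$ are finitely generated. So these morphisms have representatives that form an equivariant family of isometries for every sufficiently large $n$. Lemma 2, applied at each such $n$, gives $W,\rho,J_v$.

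Put $j_p=J_{v_0}j^{v_0}_p$. Then $j_p^*j_q=\kappa(p,q)$. If $q\in\Phi$ and $e\in\mathcal E_0$ is adjacent to $v$ and $v'$, then
$$J_vj^v_q=J_vi_{ve}\kappa(e,q)=J_{v'}i_{v'e}\kappa(e,q)=J_{v'}j^{v'}_q.$$
Following a geodesic from $y_0$ to $ky_0$ shows that $J_{kv_0}j_q^{kv_0}=j_q$ for $k\in\Sigma$. Hence, when $p,kp\in\Phi$,
$$\rho(k)j_p=J_{kv_0}j^{kv_0}_{kp}k=j_{kp}k.$$
This solves the finite problem.

In the based case, choose the wall realizations based. The extended kernel is then based, so the piece realizations can be chosen based. The last assertion of Lemma 2 completes the proof. ∎

**Proof of Theorem B.** First assume (S1)–(S4). The set $X$ with the trivial order is a $G$-pattern. Choose a vertex $o$ and an equivariant map $X\to G$, $x\mapsto g_x$, with $g_o=1$.

Let every $L_x$ be the object $E=(B^{d_n})$, and let $G$ act by identity maps. The maps $\tau_n$ define a genuine unitary representation $\bar\tau$ on $\bar E$. Take the model $\mathcal H=H(X)\otimes\bar E$, with
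$$\iota_xu=\xi_x\otimes\bar\tau(g_x)u.$$
Then $\iota_x^*\iota_y=t^{d(x,y)}\bar\tau(g_x^{-1}g_y)$ is liftable. Put $\kappa(x,x)=1$, and choose lifts on orbit representatives of unordered pairs of distinct vertices. By Lemma 4(c), this defines a kernel. If $B=\mathbb C$, it is based for the standard bases.

Proposition 8 gives a realization with $j_o^*\rho(g)j_o=\kappa(o,go)$. Thus
$$\|j_{o,n}^*\rho_n(g)j_{o,n}-t^{d(o,go)}\tau_n(g)\|\to0.$$
Let $t\to1$ and diagonalize. Adding trivial representations makes the modules free. When $B=\mathbb C$, the images are finite.

A general cubulated hyperbolic group $G'$ has a finite-index subgroup $G$ satisfying (S1)–(S4), by [Ag] and Section 2. Write $G'=\bigsqcup_{i=1}^mt_iG$. Induce the $\rho_n$ to $G'$, and use the isometries $u\mapsto m^{-1/2}(j_n\tau_n(t_i)^*u)_i$. ∎

## 7. Property FD and lifting

We use two standard results. Full C\*-algebras of countable free groups have the LP [K2]. For a separable domain, the ucp maps into a given quotient that have ucp lifts form a point-norm closed set [Ar]. Consequently, a separable C\*-algebra has the LP if its identity map is a point-norm limit of ucp factorizations through algebras with the LP.

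The next lemma is a variant of the co-amenability arguments in [LS, FW]. We say that a group has the LP if its full C\*-algebra does.

**Lemma 9.** *Let $G$ be any countable group. Suppose that for each finite $\Sigma\subset G$ and $\eta>0$ there are a subgroup $K$ and a finite nonempty set $D\subset K\backslash G$ such that:*

- *$|Dg\cap D|\ge(1-\eta)|D|$ for all $g\in\Sigma$;*
- *$K$ has FD and the LP;*
- *every finite-index subgroup of $K$ is an intersection of finite-index subgroups of $G$.*

*Then $G$ has FD and the LP. In particular, this holds if a finite-index subgroup has both properties.*

*Proof.* Write $D=\{Kt_1,\dots,Kt_m\}$, and let $\mathbb E:C^*(G)\to C^*(K)$ be the conditional expectation. Define ucp maps
$$C^*(G)\xrightarrow{\ \alpha\ }M_m(C^*(K))\xrightarrow{\ \beta\ }C^*(G)$$
by
$$\alpha(x)=(\mathbb E(t_ixt_j^{-1}))_{ij},\qquad\beta((x_{ij}))=\frac1m\sum_{i,j}t_i^{-1}x_{ij}t_j.$$
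Then $\beta\alpha(g)=\frac{|Dg\cap D|}{m}\,g$. These factorizations approximate the identity. Since the LP passes to matrix algebras, $G$ has the LP.

Let $\varphi$ be a state on $C^*(G)$. By FD for $K$, the state $\varphi\beta$ is a limit of vector states of representations $\mathrm{id}\otimes\sigma$, with $\sigma$ of finite image. Composing such a state with $\alpha$ gives a vector state of $\operatorname{Ind}_K^G\sigma$. This representation is contained in a multiple of $\ell^2(G/\ker\sigma)$. By the third hypothesis, the latter is weakly contained in the finite-image representations of $G$. So $\varphi\beta\alpha$, and hence $\varphi$, is a limit of states factoring through finite quotients. ∎

**Proposition 10.** *Cubulated hyperbolic groups have FD and the LP.*

*Proof.* By Lemma 9 we may assume (S1)–(S4). We produce asymptotic representations using quasicentral approximate units [Ar], in the spirit of [S2].

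Let $\tau$ be a unitary representation of $G$ on a Hilbert space or module $E$. Apply the first construction in Lemma 2, which also works for Hilbert spaces, with $Y=X$, all $W_v=L_e=E$, the action $\tau$, and $i_{ve}=1$. It exhibits $\tau$ as the first coordinate summand of a representation $\rho$ on $W=E^m$. Moreover, $\rho$ is the composite of $\theta:G\to\mathbb A$ with the representation $a\mapsto\sigma_a$.

Put $p_a=(1-\sigma_a)/2$, so that $\sigma_a=\exp(i\pi p_a)$. The projections $p_a,p_b$ commute when $a,b$ cross. For each $g\in G$, fix a word representing $\theta(g)$.

*FD.* Let $E$ be a separable Hilbert space. Choose finite-rank positive contractions $e_n$ on $W$, converging strongly to $1$, with $\|[e_n,p_a]\|\to0$ for every colour $a$. The unitaries
$$u_{a,n}=\exp(i\pi e_np_ae_n)$$
preserve the finite-dimensional space $e_nW$ and converge $*$-strongly to $\sigma_a$. For crossing colours, their commutators tend to zero in norm.

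Substituting these unitaries into the chosen words gives an asymptotic representation $\tau_n$ of $G$ on $e_nW$. It satisfies
$$\langle\tau_n(g)e_n\psi,e_n\psi\rangle\to\langle\rho(g)\psi,\psi\rangle\qquad(\psi\in W).$$
By Theorem B, this limit is a pointwise limit of positive definite functions of finite-image representations. Since $\tau\subset\rho$ was arbitrary, $G$ has FD.

*LP.* Take $E=C^*(G)$ with its canonical representation. Let $q:B=C^*(F)\to C^*(G)$ be a quotient map, where $F$ is a finitely generated free group. Lift $p_a$ to self-adjoint elements $b_a\in M_m(B)$. Let $(e_n)$ be a quasicentral approximate unit for $M_m(\ker q)$.

The unitaries
$$u_{a,n}=\exp\big(i\pi(1-e_n)b_a(1-e_n)\big)$$
lift $\sigma_a$. For crossing colours $a,a'$ they asymptotically commute, because $[b_a,b_{a'}]\in M_m(\ker q)$. They therefore give an asymptotic representation $\tau_n:G\to U(M_m(B))$ lifting $\rho$.

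Apply Theorem B and take the $(1,1)$ entries of the compressions. We obtain ucp maps $\psi_n:C^*(G)\to B$ with $q\psi_n\to\mathrm{id}$ pointwise in norm. Hence $C^*(G)$ has the LP. ∎

## 8. Cutting the flats

We now drop hyperbolicity and (S4).

**Lemma 11.** *Suppose $G$ satisfies (S1)–(S3) and contains no $F_2\times F_2$. For every $0<\eta<1$, there are a finite-index normal subgroup $G_0$ and a $G_0$-invariant set $\mathcal Z$ of hyperplanes such that:*

- *at most a proportion $\eta$ of the edges of $X/G_0$ are dual to $\mathcal Z$;*
- *after deleting the edges dual to $\mathcal Z$, every component of $X$ is hyperbolic.*

*Proof.* For a set $A$ of colours, an *$A$-leaf* is a component of the subgraph of $X$ formed by the edges with colours in $A$. Its stabilizer acts cocompactly on it, and there are finitely many orbits of leaves. Call a leaf *abelian* if its stabilizer is abelian. We will choose $\mathcal Z$ so that geodesics in abelian leaves that do not cross $\mathcal Z$ have bounded length.

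Fix a colour $c$. Let $T$ be the tree whose vertices are the pieces of $X$ and whose edges are the hyperplanes of colour $c$. A geodesic in $X$ projects to a geodesic in $T$, of length equal to its number of $c$-edges.

A finitely generated abelian group acting on a tree without inversions either fixes a vertex or preserves the axis of one of its hyperbolic elements. So the image of an abelian leaf in $T$ is bounded or lies within bounded distance of such an axis. Let $\mathcal L$ be the set of these axes. It is a finite union of $G$-orbits.

By (Sep), there is a finite-index normal subgroup $G_1$ such that consecutive edges of any line in $\mathcal L$ lie in different $G_1$-orbits. These lines, with both orientations, therefore wind around finitely many non-backtracking closed paths in the finite graph $\Theta=T/G_1$. Let $M$ be the total length of those paths.

Choose $\ell$ with $M(1-\eta/2)^\ell\le\eta/2$, and a finite cover $\Theta'\to\Theta$ of girth greater than $\ell$. Lift $T\to\Theta$ to a map $T\to\Theta'$. The group $G_1$ permutes the finitely many lifts, so this map is invariant under a finite-index subgroup.

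Each oriented segment of length $\ell$ in a line of $\mathcal L$ maps to a path with $\ell$ distinct edges. Each edge of $\Theta'$ is the first edge of at most $M$ such paths. Select edges of $\Theta'$ independently with probability $\eta/2$. Then also select the first edge of every such path that was missed. Each edge is selected with probability at most $\eta$.

Let $\mathcal Z$ be the union, over all colours, of the preimages of the selected edges. It is invariant under a finite-index normal subgroup $G_0$ that does not depend on the random choices. So some outcome has the first required property. Every segment of length $\ell$ in a line of $\mathcal L$ contains an element of $\mathcal Z$. Hence a geodesic in an abelian leaf that avoids $\mathcal Z$ has boundedly many edges of each colour, as we wanted.

A component $Y$ of the cut complex is an intersection of half-spaces, hence convex. If it is not hyperbolic, it contains isometrically embedded $n\times n$ grids for every $n$ [CDEHV]. Let $A,A'$ be the sets of colours on the two sides of such a grid at a corner $y$. Every colour in $A$ crosses every colour in $A'$, so $\langle A\cup A'\rangle=\langle A\rangle\times\langle A'\rangle$ in $\mathbb A$.

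The embedding $\theta$ based at $y$ maps the stabilizers of the $A$-leaf and the $A'$-leaf through $y$ into these two factors. So one of the stabilizers contains no $F_2$. It is abelian, because two elements of a right-angled Artin group either commute or generate $F_2$ [Ba]. One side of the grid is thus a geodesic of length $n$ in an abelian leaf that avoids $\mathcal Z$. This is impossible for large $n$. ∎

**Proof of Theorem A.** Suppose $G$ contains no $F_2\times F_2$. By Lemma 9 we may assume (S1)–(S3). Fix a vertex $o$, a finite set $\Sigma\subset G$, and a path from $o$ to $go$ for each $g\in\Sigma$. Apply Lemma 11 with a small $\eta$.

Call a coset $G_0t$ *bad* if the $t$-translate of one of these paths crosses $\mathcal Z$. The action on edges is free. So the proportion of bad cosets is at most $C\eta$, where $C$ is the total length of the paths times the number of edges of $X/G$.

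Partition $G_0\backslash G$ according to the $G_0$-orbit of the component containing $to$. In some class, corresponding to a component $Y$, the proportion of bad cosets is at most $C\eta$. Let $K$ be the stabilizer of $Y$ in $G_0$. This class is in natural bijection with
$$D=\{Kt:to\in Y\}\subset K\backslash G.$$
Hence $|Dg\cap D|\ge(1-C\eta)|D|$ for all $g\in\Sigma$.

The group $K$ acts freely and cocompactly on the hyperbolic convex set $Y$. It has FD and the LP by Proposition 10, and (Sep) applies to each of its finite-index subgroups. By Lemma 9, $G$ has FD and the LP. ∎

We end by returning to the commutative algebras of [Ko].

**Corollary 12.** *Let $\Gamma$ be a finite graph with no induced square, and let $Z_v$, $v\in\Gamma$, be nonempty compact metric spaces. Let $\mathcal A$ be the universal unital C\*-algebra generated by unital copies of the $C(Z_v)$ that commute at adjacent vertices. Then $\mathcal A$ is RFD and has the LP.*

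*Proof.* The graph product $\Lambda_m$ of copies of $\mathbb Z/m$ over $\Gamma$ is hyperbolic and cubulated [Me, Da]. Choose partitions of unity $(f_{v,i})_{i\le m}$ on $Z_v$ with small supports, and points $z_{v,i}$ in those supports. Evaluation at these points defines a homomorphism $\alpha:\mathcal A\to C^*(\Lambda_m)$.

Choose a unitary $U_v\in M_m(C(Z_v))$ with first column $(f_{v,i}^{1/2})_i$. For example, reflect in the line spanned by the sum of this column and the first basis vector. Place the projections $U_v^*e_{ii}U_v$ in the $v$-th matrix factor of $(\bigotimes_vM_m)\otimes\mathcal A$. They commute for adjacent vertices, so they define a representation of $C^*(\Lambda_m)$.

Compressing by the first basis vector in each factor gives a ucp map $\beta:C^*(\Lambda_m)\to\mathcal A$, with
$$\beta\alpha(f)=\sum_if(z_{v,i})f_{v,i}\qquad(f\in C(Z_v)).$$
As the supports shrink, $\beta\alpha$ tends to the identity on each $C(Z_v)$. By the multiplicative domain theorem, applied to the induced map into $\ell^\infty(\mathcal A)/c_0(\mathcal A)$, it tends to the identity on all of $\mathcal A$. Both conclusions now follow from Proposition 10. ∎
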